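# The statistical and computational limits of empirical sensitivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Iverson, Kamath, Mouzakis and Smith asked how little an accurate estimator of a Gaussian mean can move when $k=\eta n$ of its $n$ samples in $\mathbb R^d$ are replaced. They found the answer up to logarithmic factors and left the polynomial-time case open.

We determine the statistical rate up to constants. It differs from both previously known bounds. We then determine the polynomial-time rate up to logarithmic factors, through a new estimator and a matching reduction from bipartite planted clique. Under the corresponding conjecture, the two rates are polynomially separated exactly when $\sqrt d\ll k\ll\sqrt{nd}$.

Finally, we give a reduction from tensor PCA to classical robust Gaussian mean estimation. It rules out the optimal error $O(\eta)$ in polynomial time, even with $\mathrm{poly}(d)/\eta^2$ samples.

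## 1. Introduction

A dataset is a matrix $x\in\mathbb R^{n\times d}$ whose rows are the samples, and $\bar x$ is their mean. Adding a vector to a dataset means adding it to every row. Under $P_\mu$ the rows of $X$ are independent $N(\mu,I)$.

Throughout, $1\le k\le n/10$ and $\eta=k/n$. We call $y$ a *$k$-corruption* of $x$ if they differ in at most $k$ rows. Following [IKMS], for a measurable estimator $f$ put

$$\mathrm{Sens}_k(f,x)=\sup_{y\text{ a $k$-corruption of }x}\|f(y)-f(x)\|,\qquad \mathrm{ES}_k(f)=\sup_\mu\big(\mathbb E_\mu\,\mathrm{Sens}_k(f,X)^2\big)^{1/2}.$$

Call $f$ *$L$-accurate* if $\mathbb E_\mu\|f(X)-\mu\|^2\le L^2d/n$ for every $\mu$.

### 1.1 Previous results

**Lower bound.** By [IKMS, Theorem 3.1], if $n\ge n_0(L)$, every $L$-accurate $f$ satisfies

$$\mathrm{ES}_k(f)\ge c_L\big(\eta+\sqrt{\eta d/n}\big).\tag{1}$$

**Upper bounds.** Using estimators of Chen, Ding, Majid and McKelvie [CDMM], the same paper obtains two high-probability sensitivity bounds:

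- $O(\eta\sqrt{\log(1/\eta)}+\sqrt{\eta d/n})$, by an inefficient estimator;
- $\tilde O(\eta+\sqrt\eta\,(d/n)^{1/4})$ for $n\ge d$, in polynomial time.

**The open problem.** [IKMS] ask whether efficient accurate estimators can attain (1), or whether the second upper bound is inherent. There is low-degree evidence of hardness in [CDMM], but only for estimators that track the sample mean. As [IKMS] point out, this does not cover general accurate estimators.

**Classical robustness.** When $\eta\ge\sqrt{d/n}$, sensitivity $O(\eta)$ implies robust estimation of $\mu$ with the optimal error $O(\eta)$. The best known polynomial-time error is $O(\eta\sqrt{\log(1/\eta)})$ [DKKLMS]. The evidence for this gap comes from restricted models, beginning with the statistical query bound of [DKS]. The reductions I know of concern other problems: non-Gaussian data [HL] and sparse means [BB].

### 1.2 New results

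Define

$$R_{\rm stat}=\sqrt{\frac{\eta d}{n}}+\eta\sqrt{\min\Big\{d,\ \log\Big(e+\frac{nd}{k^2}\Big)\Big\}},$$

$$R_{\rm poly}=\eta+\sqrt{\frac{\eta d}{n}}+\Gamma,\qquad \Gamma=\min\Big\{\eta\,d^{1/4},\ \sqrt\eta\,(d/n)^{1/4}\Big\}.$$

**Theorem 1 (exact statistical rate).** For all $n,d,k$ there is an $O(1)$-accurate estimator with $\mathrm{ES}_k=O(R_{\rm stat})$. Conversely, if $n\ge n_0(L)$, every $L$-accurate estimator has $\mathrm{ES}_k\ge c_LR_{\rm stat}$.

In particular, (1) is not tight. For $k=d$ and $n=d^2$ the truth is $\eta\sqrt{\log d}$, not $\eta$.

**Theorem 2 (polynomial-time estimator).** There is a polynomial-time estimator $f$ with mean squared error at most $d/n+O(n^{-2})$ such that, simultaneously for all $k\le n/10$,

$$\mathrm{ES}_k(f)=O\big(R_{\rm poly}\sqrt{\log(nd)}\big).$$

The computational lower bounds use two existing conjectures. To *solve* a testing problem means to make both error probabilities tend to zero. Tests may be randomized and non-uniform. As is customary for such reductions, we ignore numerical precision.

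- **Bipartite planted clique conjecture** [BB]. Let $N,d$ be polynomially related, $K=o(\sqrt N)$ and $K'=o(\sqrt d)$. The problem is to distinguish a uniform matrix in $\{\pm1\}^{N\times d}$ from one in which a uniformly random $K\times K'$ submatrix is overwritten by $+1$. It cannot be solved in polynomial time.

- **Tensor PCA conjecture** (see [RM, BH]). Fix $M\ge3$ and $\epsilon>0$. Let $G\in(\mathbb R^d)^{\otimes M}$ have independent $N(0,1)$ entries, and let $v$ be uniform in $\{\pm d^{-1/2}\}^d$. Distinguishing $G$ from $d^{M/4-\epsilon}v^{\otimes M}+G$ cannot be solved in polynomial time. We only use $\epsilon=1$ and odd $M$.

**Theorem 3 (matching hardness).** Assume the bipartite planted clique conjecture. Fix $L$, let $d=n^{\Theta(1)}$, and let $k=k(n)$ be arbitrary. No $L$-accurate polynomial-time estimator satisfies $\mathrm{ES}_k\le R_{\rm poly}/\log^{11}n$ for all large $n$.

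For $n\ge d$, and ignoring logarithms, Theorems 1–3 give the following picture.

| Corruptions | Optimal polynomial-time sensitivity | Gap from the statistical rate? |
|---|---|---|
| $k\le\sqrt d$ | $\sqrt{\eta d/n}$ | no |
| $\sqrt d\ll k\le\sqrt n$ | $\eta\,d^{1/4}$ | yes |
| $\sqrt n\le k\ll\sqrt{nd}$ | $\sqrt\eta\,(d/n)^{1/4}$ | yes |
| $k\ge\sqrt{nd}$ | $\eta$ | no |

So neither alternative in the open problem holds throughout. The statistical rate is not efficiently attainable: at $k=d$ the gap is $\min\{d,n/d\}^{1/4}$. But the known efficient rate can be improved polynomially when $k\ll\sqrt n$ and $d\ll n$.

In the last row, a gap larger than any constant remains.

**Theorem 4 (optimal robust mean estimation is hard).** Assume the tensor PCA conjecture. Fix $C\ge1$ and an integer $a\ge1$. For every sufficiently large integer $b$, with $\eta=d^{-b}$ and $n=d^a/\eta^2$, no polynomial-time algorithm has the following guarantee for all large $d$:

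> For every $\mu$, given an adversarial $\eta n$-corruption of $X\sim P_\mu$, it outputs $\hat\mu$ with $\|\hat\mu-\mu\|\le C\eta$ with probability at least $2/3$.

To my knowledge, this is the first reduction-based hardness result for robust estimation of an unrestricted Gaussian mean. It covers all polynomial-time algorithms, but it is quantitatively weaker than [DKS]. It does not give the factor $\sqrt{\log(1/\eta)}$, and it does not exclude algorithms whose sample size is a higher power of $1/\eta$.

Below, $\lesssim$ hides absolute constants, and $\|\cdot\|$ is the Euclidean or operator norm.

## 2. The upper bound in Theorem 1

We use directional trimmed means, in the spirit of [LM]. The key choice is to trim about $k+k^2/d$ points, which can be far more than the number corrupted.

Fix an integer $m$ with $2k\le m\le n/3$. For $a\in\mathbb R^n$, let $a_{(1)}\le\dots\le a_{(n)}$ be its sorted entries, and let $\mathrm{Top}_j(a)$ be the sum of the $j$ largest. Put

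$$T(a)=\frac1{n-2m}\sum_{i=m+1}^{n-m}a_{(i)}=\frac{\sum_i a_i-\mathrm{Top}_m(a)+\mathrm{Top}_m(-a)}{n-2m}.$$

Let $f(y)$ be the minimum-norm minimizer of

$$\theta\mapsto\sup_{\|v\|=1}|T(yv)-\langle v,\theta\rangle|.$$

Our bounds hold for every minimizer, so we may assume $\mu=0$.

Let $U_j$ and $V_j$ be the maximum and minimum of $\mathrm{Top}_j(Xv)$ over unit vectors $v$. The function $\mathrm{Top}_j$ is a maximum of $\binom nj$ linear forms of norm $\sqrt j$. Its mean $w_j$ at a standard Gaussian vector is therefore at most $j\sqrt{2\log(en/j)}$. The Chevet–Gordon inequalities [Gor] give

$$w_j-\sqrt{jd}\le\mathbb EV_j\le\mathbb EU_j\le w_j+\sqrt{jd}.$$

Both $U_j$ and $V_j$ are $\sqrt j$-Lipschitz in $X$, so their variances are at most $j$. Also $U_j\ge0$. Hence

$$\|U_j-V_j\|_{L^2}\le4\sqrt{jd},\qquad \|U_j\|_{L^2}\le j\sqrt{2\log(en/j)}+2\sqrt{jd}.\tag{2}$$

**Clean data.** Let $A=\sup_v|T(Xv)-\langle v,\bar X\rangle|$. The formula for $T$ gives $A\le\frac3n(2m\|\bar X\|+U_m-V_m)$. By (2),

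$$\|A\|_{L^2}\lesssim\sqrt{md}/n.$$

**Corrupted data.** If $a'$ differs from $a$ in at most $k$ entries, then $a_{(i-k)}\le a'_{(i)}\le a_{(i+k)}$. Put $j=m-k+1\ge m/2$. Summing over $i$ and telescoping,

$$|T(a')-T(a)|\le\frac{k\,(a_{(n-j+1)}-a_{(j)})}{n-2m}\le3\eta\,\frac{\mathrm{Top}_j(a)+\mathrm{Top}_j(-a)}{j}.$$

Let $A'$ be the supremum of $|T(Yv)-T(Xv)|$ over unit $v$ and $k$-corruptions $Y$. Then $A'\le6\eta U_j/j$, so

$$\|A'\|_{L^2}\lesssim\eta\big(\sqrt{\log(2en/m)}+\sqrt{d/m}\big).\tag{3}$$

**Conclusion.** Comparing the minimizer with $\theta=\bar X$ gives

$$\|f(X)-\bar X\|\le2A,\qquad \|f(Y)-\bar X\|\le2(A+A').$$

Thus $f$ is $O(1)$-accurate and $\mathrm{Sens}_k(f,X)\le4A+2A'$. Choosing $m=\min\{\lfloor n/3\rfloor,\max\{2k,\lceil k^2/d\rceil\}\}$ yields

$$\mathrm{ES}_k(f)\lesssim\sqrt{\eta d/n}+\eta\sqrt{\log(e+nd/k^2)}.$$

Alternatively, apply $T$ with $m=\lfloor n/3\rfloor$ to each coordinate. By the one-dimensional case of the bounds on $A$ and $A'$, this estimator is $O(1)$-accurate and has $\mathrm{ES}_k\lesssim\eta\sqrt d$. The better of the two estimators attains $O(R_{\rm stat})$. ∎

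## 3. Insensitive estimators cancel shifts of the sample mean

Write an estimator as the sample mean plus a correction. If the estimator is insensitive, the correction must undo any shift of the sample mean caused by a corruption. The next lemma gives the correction useful symmetries, by averaging as in the Hunt–Stein theorem.

**Lemma 5.** Let $0<\varepsilon\le1$ and $B\ge n^{-1/2}$. Suppose that for every $\mu$,

$$P_\mu(\|f(X)-\bar X\|>B/2)\le\varepsilon,\qquad \mathbb E_\mu\min\{\mathrm{Sens}_k(f,X),2B\}\le s.$$

Then there is $g:\mathbb R^{n\times d}\to\mathbb R^d$ with $\|g\|\le B$ and the following properties.

1. $g$ is odd, invariant under permutations of the rows, and invariant under translations.
2. Under $P_0$, the Hermite expansion of $g$ has no terms of degree less than $3$. In particular, $\mathbb E_0g=0$ and $\mathbb E_0[gX_i^\top]=0$.
3. There are functions $\alpha\ge0$ and $0\le\beta\le1$, with $\mathbb E_0\alpha\le s$ and $\mathbb E_0\beta\le\varepsilon$, such that for every $k$-corruption $y$ of $x$, writing $\Delta=\bar y-\bar x$,
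$$\|g(y)-g(x)+\Delta\|\le\alpha(x)+\|\Delta\|\big(\beta(x)+\varepsilon+\mathbf 1\{\|\Delta\|>B/2\}\big).\tag{4}$$
4. One evaluation of $f$ yields an unbiased estimate of $g(y)$ of norm at most $B$.

*Proof.* Let $\Pi$ be the projection onto the ball of radius $B$, and put $g_0(y)=\Pi(f(y)-\bar y)$. Independently draw a uniform sign $\sigma$, a uniform row permutation $\pi$, and $Z\sim N(0,(B/\varepsilon)^2I)$. Define

$$g(y)=\mathbb E\big[\sigma\,g_0\big(\sigma\pi(y-\bar y)+Z\big)\big].$$

Properties 1 and 4 are immediate.

For property 2, oddness removes degrees $0$ and $2$. By permutation invariance, $\mathbb E_0[gX_i^\top]=\mathbb E_0[g\bar X^\top]$. This vanishes because $g$ depends only on $X-\bar X$, which is independent of $\bar X$.

For property 3, put

$$x'=\sigma\pi(x-\bar x)+Z,\qquad y'=\sigma\pi(y-\bar x)+Z.$$

Then $g(x)=\mathbb E[\sigma g_0(x')]$ and $g(y)=\mathbb E[\sigma g_0(y'-\sigma\Delta)]$. Shifting $Z$ by $\pm\Delta$ changes its law by at most $\varepsilon\|\Delta\|/(2B)$ in total variation. Therefore

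$$\|g(y)-\mathbb E[\sigma g_0(y')]\|\le\varepsilon\|\Delta\|.$$

Let $u=f(x')-\bar x'$. The dataset $y'$ is a $k$-corruption of $x'$, and $\bar y'-\bar x'=\sigma\Delta$. Since $\Pi$ is $1$-Lipschitz,

$$\|g_0(y')-\Pi(u-\sigma\Delta)\|\le\min\{\mathrm{Sens}_k(f,x'),2B\}.$$

The map $\mathrm{id}-\Pi$ is also $1$-Lipschitz, and it vanishes on the ball. Hence

$$\|\Pi(u-\sigma\Delta)-\Pi(u)+\sigma\Delta\|\le\|\Delta\|\big(\mathbf 1\{\|u\|>B/2\}+\mathbf 1\{\|\Delta\|>B/2\}\big).$$

These three bounds give (4), with $\alpha(x)=\mathbb E\min\{\mathrm{Sens}_k(f,x'),2B\}$ and $\beta(x)=\Pr(\|u\|>B/2)$.

Finally, if $x\sim P_0$, the law of $x'$ is the mixture of $P_\mu$ over $\mu\sim N(0,(B^2/\varepsilon^2-1/n)I)$. The hypotheses therefore bound $\mathbb E_0\alpha$ and $\mathbb E_0\beta$. ∎

## 4. The lower bound in Theorem 1

Let $f$ be $L$-accurate. By Chebyshev's inequality, Lemma 5 applies with

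$$s=\mathrm{ES}_k(f),\qquad\varepsilon=1/100,\qquad B=20(L+1)\sqrt{d/n}.$$

Put $\lambda=k^2/n$ and $\Lambda=\log(d/\lambda)$. Note that

$$B\sqrt\lambda=20(L+1)\,\eta\sqrt d.\tag{5}$$

In view of (1), it suffices to prove $s\ge c_L\eta\sqrt{\min\{d,\Lambda\}}$ when $\min\{d,\Lambda\}$ exceeds a large constant depending on $L$.

Let $X\sim P_0$, and let $S$ be an independent uniform $k$-subset of $[n]$. In each of two cases we corrupt the rows in $S$ along a hidden random direction. By (4), small sensitivity forces $g$ to correlate with that direction. We show that it cannot.

### Case 1: $\Lambda\le\sqrt d$

This case extends the comparison of local and global shifts in [IKMS] to an unknown direction.

Let $\delta^2=c\Lambda$, where $c=c(L)\le1/4$ is small. Draw $v$ uniformly from $\{\pm d^{-1/2}\}^d$ and put $Y=X+\delta\mathbf 1_Sv^\top$. Then $\Delta=\eta\delta v$, and $\|\Delta\|^2=\lambda\delta^2/n\le d/n\le B^2/4$. Taking inner products with $v$ in (4) and averaging,

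$$\big|\mathbb E\langle g(Y),v\rangle+\eta\delta\big|\le s+\eta\delta/50.\tag{6}$$

By translation invariance, $g(Y)=g(X+av^\top)$, where $a=\delta(\mathbf 1_S-\eta\mathbf 1)$. Let $\mathcal L_{S,v}$ be the density of $X+av^\top$ with respect to $P_0$, and put $U=\mathbb E_{S,v}[v\,\mathcal L_{S,v}]$. Then

$$|\mathbb E\langle g(Y),v\rangle|=|\mathbb E_0\langle g,U\rangle|\le B\,(\mathbb E_0\|U\|^2)^{1/2}.$$

Take an independent copy $(S',v')$, and write $t=\langle v,v'\rangle$ and $H=|S\cap S'|$. We have

$$\mathbb E_0[\mathcal L_{S,v}\mathcal L_{S',v'}]=e^{t\langle a,a'\rangle}=e^{\delta^2t(H-\lambda)}.$$

Set $\phi(u)=\mathbb Ee^{u(H-\lambda)}$. Since $\mathbb EH=\lambda$, Jensen's inequality gives $\phi\ge1$. Since also $\mathbb Et=0$,

$$\mathbb E_0\|U\|^2=\mathbb E\big[t(\phi(\delta^2t)-1)\big]\le\mathbb E\big[\mathbf 1_{t>0}\,t(\phi(\delta^2t)-1)\big].$$

Comparing $H$ with $\mathrm{Bin}(k,\eta)$ [Hoe63] gives, for $u\ge0$,

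$$\log\phi(u)\le\lambda(e^u-1-u)\le\lambda u^2e^u/2.$$

Let $w=t\sqrt d>0$. Then $\log\phi(\delta^2t)\le\psi$, where $\psi=\frac{\lambda\delta^4}{2d}w^2e^{\delta^2t}$. We bound $\psi$ in two ways:

- Since $t\le1$ and $\delta^4e^{\delta^2}\le e^{4\delta^2}/2\le d/(2\lambda)$, we have $\psi\le w^2/4$.
- Since $\delta^2\le\sqrt d$, we have $\psi\le\frac{\lambda\delta^4}{2d}w^2e^w$.

Using $e^\psi-1\le\psi e^\psi$ and $\Pr(|w|>x)\le2e^{-x^2/2}$, we obtain

$$\mathbb E_0\|U\|^2\le\frac{\lambda\delta^4}{2d^{3/2}}\,\mathbb E\big[|w|^3e^{|w|+w^2/4}\big]\lesssim\frac{\lambda\delta^4}{d^{3/2}}.$$

By (5),

$$|\mathbb E\langle g(Y),v\rangle|\lesssim(L+1)\eta\delta^2d^{-1/4}\le(L+1)\sqrt c\,\eta\delta.$$

For small $c$, the left side is at most $\eta\delta/4$. Then (6) gives $s\ge\eta\delta/2$, as required.

### Case 2: $\Lambda>\sqrt d$

Here the shift is so large that we must also preserve the typical norms of the corrupted points.

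Let $\tau^2=\min\{d,\Lambda\}/(24d)$. We may assume $\tau^2d\ge1$. Draw $z\sim N(0,I_d)$, and put

$$Y_i=\tau z+\sqrt{1-\tau^2}\,X_i\quad(i\in S),\qquad Y_i=X_i\quad(i\notin S).$$

Let $1+h_z$ be the density of $N(\tau z,(1-\tau^2)I)$ with respect to $N(0,I)$, and put $\chi=\chi(z)=\mathbb E_0h_z(X_1)^2$. Gaussian integration gives

$$1+\chi=(1-\tau^4)^{-d/2}e^{\tau^2\|z\|^2/(1+\tau^2)},\qquad \mathbb E_z\chi^2\le(1-\tau^4)^{-d}(1-4\tau^2)^{-d/2}\le e^{6\tau^2d}\le e^{\Lambda/4}.$$

Given $z$, the density of $Y$ with respect to $P_0$ is

$$\sum_{T\subseteq[n]}\Pr(T\subseteq S)\prod_{i\in T}h_z(x_i)=1+\eta\sum_ih_z(x_i)+Q_z(x),$$

where $Q_z$ collects the terms with $|T|\ge2$. The summands are orthogonal, and $\Pr(T\subseteq S)\le\eta^{|T|}$. Hence

$$\mathbb E_0Q_z^2\le\sum_{j\ge2}(\lambda\chi)^j/j!.$$

If $\lambda\chi\le1$, this gives $\mathbb E_0|Q_z|\le\lambda\chi$. Otherwise the triangle inequality gives $\mathbb E_0|Q_z|\le2+\sqrt{\lambda\chi}$. In both cases $\mathbb E_0|Q_z|\le3\lambda\chi$.

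A corrupted row is marginally $N(0,I)$, and the conditional mean of $z$ given that this row equals $x$ is $\tau x$. Thus $\mathbb E_z[zh_z(x)]=\tau x$. By property 2 of Lemma 5, the terms with $|T|\le1$ contribute nothing to $\mathbb E\langle g(Y),z\rangle$. By (5) and $\lambda=de^{-\Lambda}$,

$$|\mathbb E\langle g(Y),z\rangle|\le3B\lambda\sqrt d\,e^{\Lambda/8}=60(L+1)\,de^{-3\Lambda/8}\cdot\eta\sqrt d\le\eta\tau d/10.$$

The last step holds for large $d$, because $\Lambda>\sqrt d$.

The shift $\Delta=\bar Y-\bar X$ is a centered spherical Gaussian with variance at most $\frac{25}{24}\eta^2\tau^2$ per coordinate. It satisfies

$$\mathbb E\langle\Delta,z\rangle=\eta\tau d,\qquad \big(\mathbb E\|z\|^2\|\Delta\|^2\big)^{1/2}\le2\eta\tau d,\qquad \Pr(\|\Delta\|>B/2)\le\lambda\le\tfrac1{100}.$$

Take inner products with $z$ in (4) and average. Since $z$ is independent of $X$, Cauchy–Schwarz gives

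$$0.9\,\eta\tau d\le s\sqrt d+2\eta\tau d\,(0.1+0.01+0.1).$$

Therefore $s\ge\eta\tau\sqrt d/3$. This completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

Put $\ell=\log(nd)$ and $Z_i=X_i-\bar X$. For a suitable absolute constant $C_1$, the following event $\mathcal E$ has probability at least $1-(nd)^{-8}$.

- **(a)** Every entry of every $Z_i$ has absolute value at most $\sqrt{C_1\ell}$.
- **(b)** $\|\frac1n\sum_iZ_iZ_i^\top-I\|\le\gamma$, where $\gamma=C_1\ell(\sqrt{d/n}+d/n)$.
- **(c)** $\|\sum_{i\in T}Z_iZ_i^\top\|\le C_1\ell(d+|T|)$ for every $T\subseteq[n]$.
- **(d)** If $d\le n$, then $|\langle Z_i,Z_j\rangle|\le C_1\ell\sqrt d$ for all $i\ne j$.

For $X_i-\mu$ in place of $Z_i$, these follow by union bounds from Gaussian tails and the usual singular-value bounds for Gaussian matrices [DS]. Recentering only changes the constant, since $\|\bar X-\mu\|^2\lesssim\ell d/n$ with the required probability.

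Work on $\mathcal E$, and let $Y$ be a $k$-corruption of $X$ with modified rows $\mathcal B$. We approximate $\bar X$ from $Y$, first assuming that $k$ is known.

By (a), the coordinatewise median $\mathrm{med}(Y)$ is within $\rho_0=\sqrt{C_1\ell d}$ of $\bar X$.

### Step 1: spectral reweighting

This step recovers the efficient rate of [CDMM]. We include a short proof.

Suppose we know $c$ and $\rho$ with $\|c-\bar X\|\le\rho$. By semidefinite programming, find $w\in[0,1]^n$ such that

$$\sum_i(1-w_i)\le k,\qquad\frac1n\sum_iw_i(Y_i-c)(Y_i-c)^\top\preceq(1+\gamma+\rho^2)I.$$

By (b), the indicator of the unmodified rows is feasible. Set $c'=c+\frac1n\sum_iw_i(Y_i-c)$. On inputs where the program is infeasible, set $c'=c$.

Let $u_i=1$ for $i\in\mathcal B$ and $u_i=1-w_i$ otherwise. Then $\sum_iu_i\le2k$, and

$$n(c'-\bar X)=\sum_{i\in\mathcal B}w_i(Y_i-c)-\sum_iu_i(X_i-c).\tag{7}$$

Fix a unit vector $v$. The vector $u$ is a convex combination of indicators of sets of size at most $2k$. So (c) gives

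$$\xi:=\frac1n\sum_iu_i\langle X_i-c,v\rangle^2\le2C_1\ell(d/n+2\eta)+4\eta\rho^2.$$

By (b), the unmodified rows contribute at least $1-\gamma-\xi$ to the constrained second moment in direction $v$. Thus

$$\frac1n\sum_{i\in\mathcal B}w_i\langle Y_i-c,v\rangle^2\le2\gamma+\rho^2+\xi.$$

The total weight in (7) is at most $3k$. By Cauchy–Schwarz and $\eta\le1/10$,

$$\langle c'-\bar X,v\rangle^2\le3\eta(2\gamma+\rho^2+2\xi)\le0.6\rho^2+b^2,\qquad b^2:=C_2\ell\eta\big(\sqrt{d/n}+d/n+\eta\big).$$

Start from $(\mathrm{med}(Y),\rho_0)$ and iterate, updating $\rho^2$ to $0.6\rho^2+b^2$. After $O(\ell)$ rounds,

$$\|c-\bar X\|\le2b\lesssim\sqrt\ell\,\big(\eta+\sqrt{\eta d/n}+\sqrt\eta\,(d/n)^{1/4}\big).\tag{8}$$

If $d>n$, this is already $O(\sqrt\ell\,R_{\rm poly})$.

### Step 2: deleting correlated pairs

Let $d\le n$. We turn the folklore inner-product certificate for sparse singular values (see [DHPT]) into a filter.

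The vector $c$ from (8) is within $O(\sqrt\ell)$ of $\bar X$. By (a) and (d), the vectors $a_i=X_i-c$ satisfy

$$\|a_i\|^2\le C_3\ell d,\qquad|\langle a_i,a_j\rangle|\le C_3\ell\sqrt d\quad(i\ne j).\tag{9}$$

Delete every row for which $Y_i-c$ violates the first inequality. Then, while some remaining pair violates the second, delete both rows of that pair. Let $w$ be the indicator of the surviving rows, and set $c'=c+\frac1n\sum_iw_i(Y_i-c)$.

Each deletion removes at least one modified row, so at most $k$ unmodified rows are deleted. Each of the two sums in (7) therefore consists of at most $2k$ vectors satisfying (9). Expanding its squared norm gives the bound $C_3\ell(2kd+4k^2\sqrt d)$. Hence

$$\|c'-\bar X\|\lesssim\sqrt\ell\,\big(\sqrt{\eta d/n}+\eta\,d^{1/4}\big).\tag{10}$$

Let $A_k(Y)$ be whichever output has the better guarantee, (8) or (10). Then $\|A_k(Y)-\bar X\|\le r_k$, where $r_k=C_4\sqrt\ell\,R_{\rm poly}(k)$ is increasing in $k$.

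### Step 3: unknown $k$

We use Lepski's method. Put $A_0(Y)=\bar Y$ and $r_0=0$. Let $\hat\jmath$ be the least $j\ge0$ such that

$$\|A_j(Y)-A_i(Y)\|\le2r_i\qquad\text{for all }j\le i\le n/10.$$

Define $f(Y)$ as the projection of $A_{\hat\jmath}(Y)$ onto the ball of radius $\rho_0$ about $\mathrm{med}(Y)$.

On $\mathcal E$, a $k$-corruption satisfies $\|A_i(Y)-\bar X\|\le r_i$ for all $i\ge k$. So $\hat\jmath\le k$ and $\|A_{\hat\jmath}(Y)-\bar X\|\le3r_k$. The ball contains $\bar X$, so $\|f(Y)-\bar X\|\le3r_k$. The same argument with $k=0$ gives $f(X)=\bar X$.

Whether or not $\mathcal E$ holds, every corruption of at most $n/10$ rows satisfies

$$\|f(Y)-\mu\|\le\rho_0+\sqrt d\,\max_{i,j}|X_{ij}-\mu_j|.$$

The right side has $L^4$ norm $O(\sqrt{\ell d})$. By Cauchy–Schwarz, the complement of $\mathcal E$ contributes $O(\ell d\,(nd)^{-4})=O(n^{-2})$ to both the mean squared error and $\mathrm{ES}_k(f)^2$. Since $R_{\rm poly}\ge1/n$, Theorem 2 follows. ∎

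## 6. Proof of Theorem 3

The difficulty is that an accurate estimator may differ from the sample mean by $\sqrt{d/n}$, which can be far larger than the shift we plant. Property 2 of Lemma 5 overcomes this. Mixing the input with fresh noise multiplies the planted shift by a factor $\rho$, but multiplies the estimator's own fluctuations by $\rho^3$.

**Proposition 6.** Let $d=n^{\Theta(1)}$, $d\le n$, $\sqrt d\le k\le\sqrt{nd}$, and $\log n\le\omega\le d^{1/20}$. Put

$$q=\min\{k,\sqrt n\},\qquad N=\lceil n^2/q^2\rceil,\qquad K=\lceil\sqrt N/\omega\rceil,\qquad K'=\lceil\sqrt d/\omega^2\rceil.$$

Suppose a polynomial-time estimator $f$ is $\omega$-accurate and satisfies $\sup_\mu\mathbb E_\mu\mathrm{Sens}_k(f,X)\le\Gamma/\omega^{10}$. Then bipartite planted clique with parameters $(N,d,K,K')$ can be solved in polynomial time.

*Proof.* Apply Lemma 5 with $B=\omega^2\sqrt{d/n}$, $\varepsilon=1/\omega$ and $s=\Gamma/\omega^{10}$. Put $D=\lfloor k/q\rfloor\ge1$ and $\rho=\omega^{-5}$. Checking the cases $k\le\sqrt n$ and $k>\sqrt n$ separately shows that

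$$\Gamma\asymp d^{1/4}\sqrt{D/N}.\tag{11}$$

**Step 1: make the entries Gaussian.** We use a rejection kernel, as in [MW].

Let $Q_+$ be $N(1/\omega,1)$ conditioned to be at most $\omega/2$. Its density is at most twice the standard Gaussian density. So $Q_-=2N(0,1)-Q_+$ is a probability measure, and it can be sampled by rejection.

Replace each entry $\pm1$ by a draw from $Q_\pm$, and multiply the columns by independent uniform signs. Call the result $W$. A uniform entry becomes exactly $N(0,1)$, and $Q_+$ is within $e^{-\omega^2/10}$ of $N(1/\omega,1)$ in total variation. Up to total variation $o(1)$, we therefore have

$$W=G\quad\text{(null)},\qquad W=G+\delta\mathbf 1_Sv^\top\quad\text{(planted)}.$$

Here $G$ is a standard Gaussian $N\times d$ matrix, $|S|=K$, and $\delta=\sqrt{K'}/\omega\sim d^{1/4}/\omega^2$. The unit vector $v$ satisfies $\mathbb Evv^\top=I/d$, and $G,S,v$ are independent.

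**Step 2: define a statistic.** We spread the planted rows by a linear map, adapting the Bernoulli rotations of [BB].

Let $A$ be a sum of $D$ independent uniform $n\times n$ permutation matrices, and put

$$H=\frac{A-(D/n)\mathbf 1\mathbf 1^\top}{\omega\sqrt D}.$$

Then $H\mathbf 1=0$. By the matrix Hoeffding inequality [Tro], the numerator has norm $O(\sqrt{D\log n})$ with probability $1-o(1)$. Fix an $A$ for which $\|H\|\le1$.

For $w\in\mathbb R^{N\times d}$, let $w_\iota$ consist of the rows indexed by a uniformly random $n$-tuple $\iota$ of distinct indices. With a fresh standard Gaussian matrix $G'$, define

$$Y(w)=\rho Hw_\iota+(I-\rho^2HH^\top)^{1/2}G',\qquad\Psi(w)=\mathbb E_{\iota,G'}\,g(Y(w)).$$

Since $H\mathbf 1=0$, the function $\Psi$ is translation invariant. Also, $X:=Y(G)$ has law $P_0$ and is independent of $(\iota,S,v)$.

**Step 3: the statistic is small on pure noise.** Given $G_\iota$, the matrix $Y(G)$ has the same law as $\rho U+\sqrt{1-\rho^2}\,G''$, where

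$$U=HG_\iota+(I-HH^\top)^{1/2}G'$$

and $G''$ is a fresh standard Gaussian matrix. Marginally, $U$ is standard Gaussian.

Averaging $g$ over $G''$ multiplies its degree-$j$ Hermite component by $\rho^j$. By property 2 of Lemma 5 and Jensen's inequality, $\mathbb E[g(Y(G))\mid G_\iota]$ has mean zero and second moment at most $\rho^6B^2$.

Averaging over $\iota$ forms a U-statistic of order $n$ in $N$ independent rows. Its variance is at most $n/N$ times that of its kernel [Hoe48]. Thus

$$\mathbb E\|\Psi(G)\|^2\le\frac nN\rho^6B^2=\nu^2,\qquad\nu:=\omega^{-13}\sqrt{d/N}.\tag{12}$$

**Step 4: the statistic responds to the plant.** In the planted case, let $J$ be the number of indices of $\iota$ that lie in $S$. Up to a translation, which $g$ ignores, $Y(W)$ equals

$$X+\frac{\rho\delta}{\omega\sqrt D}\,A(\mathbf 1_S)_\iota\,v^\top.$$

Each column of $A$ has at most $D$ nonzero entries and sums to $D$. This dataset therefore differs from $X$ in at most $DJ$ rows, and its mean is shifted by

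$$\Delta=\frac{\rho\delta\sqrt D}{\omega}\,\frac Jn\,v.$$

Averaging over $\iota$ gives $\mathbb E_\iota\Delta=rv$, where, by (11),

$$r=\frac{\rho\delta\sqrt D\,K}{\omega N}\sim\omega^{-9}d^{1/4}\sqrt{D/N}\asymp\Gamma/\omega^9.$$

The variable $J$ is hypergeometric with mean at most $2q/\omega$. A Chernoff bound gives $\Pr(J>q)\le2^{-q}\le2^{-\sqrt d}$. When $J\le q$, we have $DJ\le k$ and

$$\|\Delta\|\le d^{1/4}\sqrt{kq}/n\le\sqrt{d/n}\le B/2.$$

Apply (4) on this event. Since $X$ is independent of $\Delta$,

$$\mathbb E\|\Psi(W)-\Psi(G)+rv\|\le s+2\varepsilon r+2^{-\sqrt d}\,\mathrm{poly}(n)=o(r).\tag{13}$$

**Step 5: the test.** Put

$$r_0=\delta K/N\sim\omega^{-3}d^{1/4}/\sqrt N,\qquad T=\langle\Psi(W),\bar W\rangle.$$

Declare "planted" if $T<-rr_0/2$. Since $rr_0\gtrsim\omega^{-12}\sqrt d/N$, the parameters satisfy

$$\nu/\sqrt N=o(rr_0),\qquad\nu/\sqrt d=o(r),\qquad1/\sqrt N=o(r_0).\tag{14}$$

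By translation invariance, $\bar G\sim N(0,I/N)$ is independent of $(\Psi(G),\Psi(W),v)$.

In the null case, (12) and (14) give $T=O_P(\nu/\sqrt N)=o_P(rr_0)$.

In the planted case, $\bar W=\bar G+r_0v$ and $\mathbb E\langle\Psi(G),v\rangle^2\le\nu^2/d$. By (12)–(14),

$$T=-rr_0+o_P(rr_0)+O_P\Big(\frac{r_0\nu}{\sqrt d}\Big)+O_P\Big(\frac{\nu+r}{\sqrt N}\Big)=-(1+o_P(1))\,rr_0.$$

So both error probabilities tend to zero.

Finally, $B$ and $1/(rr_0)$ are polynomially bounded, and so is $\|\bar W\|$ with probability $1-o(1)$. By property 4 of Lemma 5, polynomially many evaluations of $f$ estimate $T$ to within $o_P(rr_0)$. ∎

*Proof of Theorem 3.* Suppose $\mathrm{ES}_k(f)\le R_{\rm poly}/\log^{11}n$ for all large $n$. Then (1) forces $\Gamma>\eta+\sqrt{\eta d/n}$ for all large $n$. This inequality implies $d<n$ and $\sqrt d<k<\sqrt{nd}$, and it gives $R_{\rm poly}\le2\Gamma$. Proposition 6 with $\omega=\log n$ now contradicts the conjecture. ∎

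**Remarks.**

- If the conjecture is assumed only for $K\le N^{1/2-\epsilon}$ and $K'\le d^{1/2-\epsilon}$, for every fixed $\epsilon>0$, take $\omega$ to be a small power of $n$. This excludes sensitivity $R_{\rm poly}/n^{c}$ for every fixed $c>0$.
- Lemma 5 uses only a tail bound and a truncated expectation. In Proposition 6 we have $B/n=o(\Gamma/\omega^{10})$. So the proposition also covers estimators whose accuracy and sensitivity bounds hold only with probability $1-1/n$.

## 7. Proof of Theorem 4

The target is a hidden-direction distribution of the kind introduced in [DKS]. The new step is to generate independent samples from it using a single spiked tensor.

Let $h_j$ be the orthonormal Hermite polynomials, and let $Z\sim N(0,1)$.

**Lemma 7.** For every $m$ and every $\epsilon>0$, there is a finite sum $p=\sum_jc_jh_j$ over odd $j\ge m$ with $\mathbb E|p(Z)-Z|\le\epsilon$.

*Proof.* Suppose the identity function is not in the Gaussian $L^1$ closure of $\mathrm{span}\{h_j:j\ge m\}$. By Hahn–Banach, some bounded $\psi$ satisfies $\mathbb E[\psi(Z)Z]\ne0$ and is orthogonal to every $h_j$ with $j\ge m$.

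By completeness of the Hermite basis, $\psi$ is almost everywhere a polynomial. A bounded polynomial is constant, so $\mathbb E[\psi(Z)Z]=0$, a contradiction.

Hence an approximant exists. Taking its odd part does not increase the error. ∎

Fix $m\ge2a+8$, and take $p$ from Lemma 7 with $\epsilon=1/(10C)$. Let $M$ be its degree, which is odd. Fix $b\ge M$, and recall that $\eta=d^{-b}$ and $n=d^{a+2b}$. Put

$$r=4C\eta,\qquad\tau=2r\sqrt n=8Cd^{a/2}.$$

We are given $\theta v^{\otimes M}+G$, where $\theta=0$ or $\theta=d^{M/4-1}$. The analysis holds for every fixed unit vector $v$. Constants may depend on $C$ and $p$.

**Step 1: produce all the required orders.** We use three elementary operations, each of which preserves standard Gaussian noise.

- *Cloning.* Append $t-1$ fresh Gaussian tensors, and apply an orthogonal $t\times t$ matrix whose first column is $t^{-1/2}\mathbf 1$. This gives $t$ independent tensors with signal $\theta/\sqrt t$.
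- *Partial trace.* Contract two indices and divide by $\sqrt d$. This lowers the order by $2$ and divides the signal by $\sqrt d$.
- *Attenuation.* Multiply by $u\in[-1,1]$ and add fresh noise of variance $1-u^2$.

Make $dM$ clones, to be used in $d$ independent trials. In the planted case, partial traces turn a clone into a tensor of any odd order $j\in[m,M]$, with signal

$$d^{j/4-3/2}/\sqrt M\ \ge\ d^{(a+1)/2}/\sqrt M\ \ge\ \tau|c_j|$$

for large $d$. Attenuate these tensors and concatenate them. Each trial then has a vector $W\in\mathbb R^P$, with $P\le Md^M$, such that

$$W\sim N(0,I_P)\quad\text{(null)},\qquad W\sim N\big((\tau c_jv^{\otimes j})_j,\ I_P\big)\quad\text{(planted)}.$$

**Step 2: produce independent regression samples.** Let $\varphi$ be the standard Gaussian density on $\mathbb R^d$. The normalized Hermite tensors are

$$\mathsf H_j(x)=\frac{(-1)^j\nabla^j\varphi(x)}{\sqrt{j!}\,\varphi(x)}.$$

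They satisfy $\langle\mathsf H_j(x),v^{\otimes j}\rangle=h_j(\langle v,x\rangle)$. For Gaussian $x$, tensors of different orders are uncorrelated, and the covariance of $\mathsf H_j(x)$ is the projection onto symmetric tensors. Thus $F(x)=(\mathsf H_j(x))_j\in\mathbb R^P$ satisfies $\mathbb EFF^\top\preceq I$.

Draw $x_1,\dots,x_n$ independently from $N(0,I_d)$. The coordinates of $F$ have bounded fourth moments, so

$$\mathbb E\Big\|\frac1n\sum_iF(x_i)F(x_i)^\top-\mathbb EFF^\top\Big\|_{\rm Frob}^2=O(P^2/n)=o(1).$$

Let $\mathbf F$ be the matrix with rows $F(x_i)/(2\sqrt n)$. With probability $1-o(1)$ we have $\|\mathbf F\|\le1$. On this event, draw a fresh $\zeta\sim N(0,I_n)$ and set

$$y=\mathbf FW+(I-\mathbf F\mathbf F^\top)^{1/2}\zeta.$$

Given the $x_i$, the vector $y$ is Gaussian with identity covariance. Therefore, up to total variation $o(1)$, the pairs $(x_i,y_i)$ are independent, with

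$$y_i=\xi_i\quad\text{(null)},\qquad y_i=r\,p(\langle v,x_i\rangle)+\xi_i\quad\text{(planted)},$$

where $\xi_i\sim N(0,1)$ is independent of $x_i$.

**Step 3: fold the labels into the points.** Output the points $\mathrm{sign}(y_i)\,x_i$.

In the null case they are $N(0,I)$. In the planted case, call their common law $Q$. Write $t=\langle v,x\rangle$, and let $\Phi$ be the standard normal distribution function. Since $p$ is odd, the density of $Q$ with respect to $N(0,I)$ is

$$\Phi(rp(t))+\Phi(-rp(-t))=2\Phi(rp(t)).$$

Put $\kappa=\sqrt{2/\pi}$. Taylor's theorem gives $|2\Phi(u)-1-\kappa u|\le u^2$ for all $u$. The density of $N(\kappa rv,I)$ with respect to $N(0,I)$ is $e^{\kappa rt-\kappa^2r^2/2}$, which is within $O(r^2)$ of $1+\kappa rt$ in Gaussian $L^2$. Hence, for large $d$,

$$\mathrm{TV}\big(Q,N(\kappa rv,I)\big)\le\frac{\kappa r}2\,\mathbb E|p(Z)-Z|+O(r^2)\le\eta/4.$$

Couple the two laws maximally in each row. Since $\eta n\to\infty$, at most $\eta n$ rows differ, with probability $1-o(1)$. So, up to total variation $o(1)$, the planted output is an $\eta n$-corruption of a sample from $P_{\kappa rv}$.

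**Step 4: decide.** Run the supposed algorithm on these points.

- In the null case, $\|\hat\mu\|\le C\eta$ with probability at least $2/3-o(1)$.
- In the planted case, $\kappa r>3C\eta$, so $\|\hat\mu\|>2C\eta$ with probability at least $2/3-o(1)$.

A majority vote over the $d$ independent trials has error $o(1)$. Every step takes time $\mathrm{poly}(d)$. This contradicts the tensor PCA conjecture at order $M$. ∎
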